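\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,times,fullpage,mdframed}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\Ex{\mathbb{E}}
\renewcommand\Pr{\mathbb{P}}
\newcommand\R{\mathbb{R}}
\newcommand\emm{\mathrm{e}}
\newcommand\eps{\varepsilon}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cU{\mathcal{U}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\TV[1]{\big\|#1\big\|_{\mathrm{TV}}}

\begin{document}

\title{Sampling from the Potts model on every graph,\\ up to a small change of temperature}
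\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sampling from the ferromagnetic $q$-state Potts model, in its random-cluster representation, on an arbitrary graph. For $q\geq 3$ the problem is \#BIS-hard, and Markov chains can be trapped for exponential time in a metastable phase. The polynomial-time algorithms that get around metastability rely on structure in the graph, such as randomness or expansion, to identify the phases.

Our main result needs no such structure. Fix $q\geq 1$ and two edge parameters $p_1<p_2$, however close. We give a polynomial-time algorithm that, on any graph, outputs an edge set which with high probability contains an exact sample at $p_1$ and is contained in an exact sample at $p_2$. In particular, correlations can be estimated in polynomial time on every graph at most temperatures.

The output is also a universal initialisation for the random-cluster dynamics. On any graph, if the number of open edges decorrelates in polynomial time \emph{at equilibrium} throughout $[p_1,p_2]$, then the dynamics started from our output mixes in polynomial time throughout $[p_1,p_2]$. This requires no knowledge of the phases and no annealing path from an easy temperature. The proof turns sampling into a submodular minimisation problem on pairs of correlated Brownian paths, and shows that logarithmically many subgradient steps locate every coordinate of the minimiser, up to a small change of temperature.
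\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The ferromagnetic Potts model is a distribution on vertex colourings that rewards monochromatic edges. Given a graph $G=(V,E)$ with $m$ edges, an integer $q\geq 2$ and a real $\beta>0$, a colouring $\sigma\in[q]^V$ receives a factor $\emm^{\beta}$ for each edge whose endpoints agree. We work with the equivalent random-cluster (RC) model. For reals $q\geq 1$ and $p\in(0,1)$, this is the distribution
\[
\pi_p(F)\ \propto\ q^{c(F)}p^{|F|}(1-p)^{m-|F|},\qquad F\subseteq E,
\]
where $c(F)$ counts the components of $(V,F)$. If $q$ is an integer and $p=1-\emm^{-\beta}$, then giving each component an independent uniform colour produces a Potts sample \cite{Grimmett}.

For $q\geq3$, sampling is \#BIS-hard \cite{GJ}, and it remains so on bounded-degree graphs at low temperature \cite{GSVY}. For Markov chains, the visible obstacle is metastability. On the random regular graph there is a window of temperatures in which an ordered and a disordered phase are both locally stable, and a chain that starts in the wrong one stays there for exponential time \cite{HJP,Coja}.

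A successful response has been to start the chain in the right phase. Gheissari and Sinclair \cite{GhS} developed this approach for the Ising model. For the Potts model on the random $d$-regular graph, Galanis, Goldberg and Smolarova \cite{GGS} used planting to show that the RC dynamics mixes fast from the empty set (``all-out'') in the whole disordered regime, and from the full set (``all-in'') in the ordered regime when $q\geq(5d)^5$. Galanis and \v{S}tefankovi\v{c} \cite{GS} recently covered all $q>2$, $d\geq 3$ and $\beta>0$. Polymer methods likewise expand around known phases, on lattices \cite{BCHPT} and expanders \cite{HJP}, or around an enumerated list of phases on graphs of low threshold rank \cite{Narang}.

On a general graph we do not know the phases. Some parts of the graph may be ordered and others disordered, and which is which depends on entropy as well as energy. Neither extreme configuration is then a reasonable start, and annealing from either end may cross a first-order transition. Liu and Yin \cite{LY} recently gave a sampler that works on all graphs, by optimising a concave relaxation of the Gibbs variational principle. It takes time $\exp(\tilde O(m^{1/3}))$. We ask what can be done on all graphs in polynomial time.

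\subsection{Results}
The distributions $\pi_p$ increase stochastically with $p$. Our main result is that, on every graph, we can sample in between any two of them.

\begin{theorem}\label{thm:main}
Let $q\geq 1$ and $0<p_1<p_2<1$ be reals. There is a randomised algorithm that, on input any graph $G$ with $m$ edges and $\eps\in(0,1)$, runs in time polynomial in $m/\eps$ and outputs $\hat F\subseteq E$ with the following property. There is a coupling of $\hat F$ with $F_1\sim\pi_{p_1}$ and $F_2\sim\pi_{p_2}$ such that
\[
\Pr\big[F_1\subseteq \hat F\subseteq F_2\big]\geq 1-\eps .
\]
\end{theorem}

The inclusions allow no exceptional edges. So every increasing event, even one that concerns a tiny part of the graph, has a probability that lies between its probabilities under $\pi_{p_1}$ and $\pi_{p_2}$, up to $\eps$. This gives the following.

\begin{corollary}\label{cor:most}
Let $q\geq1$ and $\gamma\in(0,1)$. There is a polynomial-time randomised algorithm that takes a graph $G$, an oracle for an increasing function $h:2^E\to[0,1]$ and a parameter $p$, and has the following guarantee. For every $G$ and $h$, and all $p\in(0,1)$ outside a set of Lebesgue measure at most $\gamma$, its output is within $\gamma$ of $\Ex_{\pi_p}[h]$ with probability at least $3/4$.
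\end{corollary}

For example, if $h$ is the indicator that $u$ and $v$ are connected, then $\frac1q+(1-\frac1q)\Ex_{\pi_p}[h]$ is the probability that $u$ and $v$ have the same Potts colour.

Our second theorem uses $\hat F$ to initialise the RC dynamics, the Markov chain that repeatedly resamples a uniformly random edge conditioned on the rest. Let $(X_t)_{t\geq0}$ be this chain at parameter $p$, started from $X_0\sim\pi_p$, and let
\[
\Gamma_p(T)=\Cov\big(|X_0|,|X_T|\big)
\]
be the equilibrium autocovariance of the number of open edges. A metastable phase of exponentially small weight contributes only an exponentially small amount to $\Gamma_p(T)$, whatever its lifetime.

\begin{theorem}\label{thm:mixing}
Let $q\geq1$ and $0<p_1<p_2<1$. There is a constant $C>0$ such that the following holds for every graph $G$ with $m$ edges, every $\eps\in(0,1)$ and every integer $T\geq1$. Suppose that
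\begin{equation}\label{eq:hyp}
\Gamma_{p'}(T)\leq \frac{\eps}{Cm}\qquad\text{for all }p'\in[p_1,p_2].
\end{equation}
Let $\hat F$ be the output of Theorem~\ref{thm:main}, run with error $\eps/(6m)$. Then, for every $p\in[p_1,p_2]$, the RC dynamics at $p$ initialised from $\hat F$ is within total variation distance $\eps$ of $\pi_p$ after $\lceil Cm^4/\eps\rceil\, T$ steps.
\end{theorem}

So $\pi_p$ can be sampled in polynomial time whenever the dynamics decorrelates in polynomial time at equilibrium on some fixed interval containing $p$, possibly as an endpoint. Nothing is assumed about other temperatures, pinnings or boundary conditions. Condition \eqref{eq:hyp} follows from mixing from all-in, from all-out, or from a typical equilibrium configuration, and it follows from a weak Poincar\'e inequality (Lemma~\ref{lem:sufficient}). Moreover, convergence can be tested empirically on every graph, without knowing whether \eqref{eq:hyp} holds (Lemma~\ref{lem:certificate}).

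\subsection{Proof outline}
Attach an independent Brownian motion to each edge, and let $W$ be the resulting path in $\R^E$. We look for a \emph{shift} $z(W)\in\R^E$ such that thresholding the coordinates of $W_1+z(W)$ gives an RC sample. The Bou\'e--Dupuis formula expresses such a shift through an optimal control problem. That problem has a continuum of stages, so it is of no direct algorithmic use.

The first step is to eliminate the control (Section~\ref{sec:variational}). At the price of a small change in $p$, we allow a last correction after all the noise has been revealed. The cheapest cost of a shift $z$ is then an explicit quadratic form. It penalises $|z(W)-z(W')|^2$, where $W'$ follows $W$ up to a random time and then continues independently, and its coefficients do not depend on $G$. The resulting objective is submodular, and a single extra path $W'$ gives a stochastic subgradient at $W$ with bounded coordinates.

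The second step is to run a subgradient method on this infinite-dimensional problem (Section~\ref{sec:algorithm}). Iterate $k$ at $W$ needs iterate $k-1$ at $W$ and at $W'$. The cost therefore doubles in each round, and we can afford only $O(\log m)$ rounds. We show that this is enough to control all the coordinates. Consider the minimiser for a slightly larger parameter. Its optimality forces the part of the current iterate that lies above it to drift downwards at a constant rate, so an exponential potential contracts by a constant factor in each round. The same holds from below.

Section~\ref{sec:reduction} states these two steps and deduces Theorem~\ref{thm:main}. For Theorem~\ref{thm:mixing} (Section~\ref{sec:mixing}), we squeeze the dynamics between two annealed chains started from $F_1$ and $F_2$. These chains appear only in the analysis.

\subsection{Further Discussion}
The closest work is that of Liu and Yin \cite{LY}. They also write a ferromagnet as the optimum of a variational problem over functions of independent noise, and convexify it with the Lov\'asz extension \cite{Lovasz}. They search over low-degree functions to estimate the optimal \emph{value}. We use a different variational problem and evaluate a near-optimal \emph{solution} at one random point, with a guarantee for each coordinate.

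Several of our ingredients are borrowed. The control formula is due to Bou\'e and Dupuis \cite{BD} and Borell \cite{Borell}, and its optimiser to F\"ollmer \cite{Follmer}. Our subgradients are Edmonds' greedy vectors \cite{Edmonds}, in the form used by Bach \cite{Bach} for real variables. Exponential potentials for iterated greedy orderings appear in work on densest subgraphs \cite{CQT}. Evaluating iterates recursively, only along sampled scenarios, is the idea behind multilevel Picard methods \cite{EHJK} and the online mirror descent of Zhang and Jaillet \cite{ZJ}. The comparison of a monotone chain with an annealed one is taken from \cite{GS}, which builds on \cite{HMRW}. There the annealing has to begin at an easy parameter, and Theorem~\ref{thm:main} is what lets it begin anywhere.

We do not obtain an FPRAS for the Potts model, and Theorem~\ref{thm:mixing} says nothing when several slowly communicating phases carry substantial weight. The exponent of the running time in Theorem~\ref{thm:main} is polynomial in $q/(p_2-p_1)$, and we have not tried to optimise it. A running time that is itself polynomial in $1/(p_2-p_1)$ would give a polynomial-time sampler in total variation, and hence an FPRAS for \#BIS.

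The proof of Theorem~\ref{thm:main} uses only that the log-weight is supermodular with bounded increments. So it also applies to the RC model on matroids. With a small change of external field in place of a change of temperature, it applies on bounded-degree graphs to the bipartite hard-core model and to the ferromagnetic Ising model with bounded fields of mixed signs.

\section{Preliminaries}\label{sec:prelims}

We assume that $m\geq 1$ and that $G$ has no isolated vertices. Running times count real arithmetic operations, comparisons, and uniform or Gaussian draws at unit cost; constants that depend only on $q,p_1,p_2$ are built into the algorithm. For vectors, $|\cdot|$ is the Euclidean norm, inequalities are coordinatewise, and adding a scalar means adding it to each coordinate. We write $\preceq$ for stochastic domination and $\cN$ for the standard normal distribution function, which is $\frac12$-Lipschitz.

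\subsection{The random-cluster dynamics}\label{sec:RC}
Let $f(F)=(|F|-|V|+c(F))\ln q$ and $\hat p=\frac{p}{p+q(1-p)}$. Then $\pi_p(F)\propto \emm^{f(F)}\hat p^{|F|}(1-\hat p)^{m-|F|}$. For $e\notin D$, the increment $\partial_ef(D)=f(D\cup\{e\})-f(D)$ is $\ln q$ if $D$ connects the endpoints of $e$, and is $0$ otherwise. It increases with $D$, so $f$ is supermodular. Set
\[
\varphi(r,a)=\frac{ra}{1+(r-1)a}\qquad(r\geq1,\ 0\leq a\leq1),
\]
which increases in both arguments. Under $\pi_p$, given that the other open edges form the set $D$, the edge $e$ is open with probability $\varphi(\emm^{\partial_ef(D)},\hat p)$.

A step of the RC dynamics picks $e$ uniformly, and opens it if a uniform number in $[0,1]$ is below this probability and closes it otherwise. Let $P_p$ be the transition matrix. In the \emph{monotone coupling}, several chains use the same edges and the same uniform numbers. If one chain is contained in another and runs at a parameter that is no larger, then the inclusion persists.

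We use Holley's criterion in the following form. Among other things, it shows that $\pi_p\preceq\pi_{p'}$ for $p\leq p'$.

\begin{lemma}[{\cite[Theorems 4.6 and 4.8]{GHM}}]\label{lem:holley}
Let $\nu,\nu'$ be strictly positive distributions on $2^E$. Suppose that
\[
\nu\big(e\in F\mid F\setminus\{e\}=D\big)\leq\nu'\big(e\in F\mid F\setminus\{e\}=D'\big)
\]
for all $e\in E$ and $D\subseteq D'\subseteq E\setminus\{e\}$. Then $\nu\preceq\nu'$, that is, $F\sim\nu$ and $F'\sim\nu'$ can be coupled with $F\subseteq F'$.
\end{lemma}

\subsection{Greedy increments of a submodular function}
Let $\cL$ be a family of subsets of a finite set that is closed under union and intersection. A function $H:\cL\to\R$ is submodular if $H(S\cup S')+H(S\cap S')\leq H(S)+H(S')$ for all $S,S'\in\cL$. The next lemma is a form of Edmonds' greedy inequality; its proof is in Appendix~\ref{app:prelims}.

\begin{lemma}\label{lem:greedy}
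Let $H:\cL\to\R$ be submodular, and let $x_1,x_2,\ldots$ be an ordering of the ground set whose prefixes $I_0=\emptyset,I_1,I_2,\ldots$ all lie in $\cL$. Put $\Delta(x_i)=H(I_i)-H(I_{i-1})$. Then, for every prefix $I$ and every $S\in\cL$,
\[
\sum_{x\in I\setminus S}\Delta(x)\geq H(S\cup I)-H(S),\qquad -\sum_{x\in S\setminus I}\Delta(x)\geq H(S\cap I)-H(S).
\]
\end{lemma}

\subsection{The Bou\'e--Dupuis formula}
Let $W=(W_t)_{t\in[0,1]}$ be a standard Brownian motion in $\R^E$, with filtration $(\cF_t)$. A \emph{drift} is a bounded progressively measurable process $(u_t)$ in $\R^E$, and we write $U_t=\int_0^tu_r\,dr$.

\begin{lemma}[\cite{BD,Borell,Follmer}, see also \cite{Lehec}]\label{lem:BD}
Let $h:\R^E\to\R$ be bounded and Lipschitz. Every drift satisfies
\[
\Ex\Big[\tfrac12\int_0^1|u_t|^2\,dt-h(W_1+U_1)\Big]\geq-\ln\Ex\big[\emm^{h(W_1)}\big].
\]
Equality holds for the drift defined by $u_t=\nabla h_t(W_t+U_t)$ for $t<1$, where $h_t(y)=\ln\Ex[\emm^{h(y+W_{1-t})}]$. For this drift, $W_1+U_1$ has density proportional to $\emm^{h(y)-|y|^2/2}$.
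\end{lemma}

The optimal drift is a measurable function of $W$. Indeed, $\nabla h_t$ is bounded and has Lipschitz constant $O((1-t)^{-1/2})$, so the equation for $U$ has a unique solution for each path.

\section{Sampling from the RC model via a variational problem}\label{sec:reduction}

\subsection{The variational problem}
In Sections~\ref{sec:reduction}--\ref{sec:algorithm} we fix $q,p_1,p_2$ as in Theorem~\ref{thm:main} and set
\[
\alpha=\frac{p_2-p_1}{4q^2},\qquad B=\frac q\alpha,\qquad s=\frac\alpha B,\qquad a=\frac{\hat p_1+\hat p_2}{2},\qquad b=\cN^{-1}(a).
\]
None of these depends on $G$. Note that $\alpha,s\leq\frac14$ and $B\geq4$. Since $p=\varphi(q,\hat p)$ and $\varphi(q,\cdot)$ is $q$-Lipschitz,
\begin{equation}\label{eq:gap}
a-\hat p_1=\hat p_2-a\geq 2q\alpha .
\end{equation}
We extend $f$ to $\R^E$ by
\[
\Phi(y)=\frac1\alpha\int_0^\alpha f\big(\{e:y_e>\ell\}\big)\,d\ell .
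\]
The function $\Phi$ is bounded, and it is increasing and $B$-Lipschitz in each coordinate. It can be evaluated in polynomial time by sorting $y$. It is also supermodular, because coordinatewise maxima and minima of vectors correspond to unions and intersections of level sets.

A \emph{shift} is a bounded measurable function $z=z(W)$ of the Brownian path, with values in $\R^E$. Let $w(t)=(1+s-t)^{-2}$. For a shift $z$ and a real $b'$, define
\begin{align*}
\cC(z)&=\frac{\Ex|z|^2}{2(1+s)}+\frac12\int_0^1w(t)\,\Ex\big|z-\Ex[z\mid\cF_t]\big|^2\,dt,\\
\cJ_{b'}(z)&=\cC(z)-\Ex\,\Phi(b'+W_1+z).
\end{align*}
We abbreviate $\cJ_b$ to $\cJ$, and write $\Sigma(z)=\Ex\sum_ez_e$.

\subsection{Two minimisers and a shift between them}
Our two technical results are the following. The first says that the minimisers of $\cJ$, after a small tilt upwards or downwards, can be compared with the RC model.

\begin{theorem}\label{thm:minimisers}
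There are shifts $z^+$ and $z^-$, with values in $[-2B,2B]^E$, such that the following hold.
\begin{enumerate}[(i)]
\item Among all shifts, $z^+$ minimises $\cJ-\alpha\Sigma$ and $z^-$ minimises $\cJ+\alpha\Sigma$.
\item The random sets
\[
A^+=\{e:(b+W_1+z^+)_e>-\alpha\},\qquad A^-=\{e:(b+W_1+z^-)_e>\alpha\}
\]
satisfy $A^+\preceq\pi_{p_2}$ and $A^-\succeq\pi_{p_1}$.
\end{enumerate}
\end{theorem}

The second says that, although we cannot compute $z^+$ or $z^-$, we can compute a vector between them.

\begin{theorem}\label{thm:between}
There is a randomised algorithm that runs in time polynomial in $m/\eps$ and outputs $W_1$ together with a vector $\hat z\in\R^E$ such that
\[
\Pr\big[z^-(W)-\alpha\leq\hat z\leq z^+(W)+\alpha\big]\geq1-\eps .
\]
Here $W$ is a Brownian path, of which the algorithm samples finitely many values.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the algorithm of Theorem~\ref{thm:between} and output $\hat F=\{e:(b+W_1+\hat z)_e>0\}$. With probability at least $1-\eps$ we have $A^-\subseteq\hat F\subseteq A^+$. By Theorem~\ref{thm:minimisers}(ii), we can extend the probability space with $F_1\sim\pi_{p_1}$ and $F_2\sim\pi_{p_2}$ such that $F_1\subseteq A^-$ and $A^+\subseteq F_2$.
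\end{proof}

Corollary~\ref{cor:most} is deduced in Appendix~\ref{app:intro}.

\section{Proof for the minimisers}\label{sec:variational}

In this section we prove Theorem~\ref{thm:minimisers}. Define
\begin{equation}\label{eq:Psi}
\Psi(y)=\max_{v\in\R^E}\Big\{\Phi(y+v)-\frac{|v|^2}{2s}\Big\}.
\end{equation}
Every maximiser lies in $[0,\alpha]^E$. Indeed, raising a negative $v_e$ to $0$ is a strict improvement. Lowering a coordinate $v_e>\alpha$ to $\alpha$ loses at most $B(v_e-\alpha)$ in the first term and gains $(v_e^2-\alpha^2)/(2s)>B(v_e-\alpha)$ in the second. Let $v(y)$ be the lexicographically smallest maximiser, which is a measurable function of $y$. Like $\Phi$, the function $\Psi$ is bounded, and is increasing and $B$-Lipschitz in each coordinate.

For a real $b'$, let $\rho_{b'}$ be the distribution on $\R^E$ with density proportional to $\exp(\Psi(y)-|y-b'|^2/2)$. We first show that minimising $\cJ_{b'}$ produces an exact sample from $\rho_{b'}$.

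\begin{lemma}\label{lem:optimal}
For every real $b'$, the functional $\cJ_{b'}$ has a minimiser $z^*$ with values in $[0,B+\alpha]^E$ such that $b'+W_1+z^*=y+v(y)$, where $y\sim\rho_{b'}$.
\end{lemma}

\begin{proof}
Let $z$ be a shift and $u$ a drift. Write $M_t=\Ex[z\mid\cF_t]$, taking a continuous version, and $\bar u_t=(M_t-U_t)/(1+s-t)$. Since $U_t$ and $u_t$ are $\cF_t$-measurable,
\[
\Ex|z-U_t|^2=\Ex|z-M_t|^2+\Ex|M_t-U_t|^2,\qquad \Ex\langle z-U_t,u_t\rangle=\Ex\langle M_t-U_t,u_t\rangle .
\]
Hence, for almost every $t$,
\[
\frac{d}{dt}\,\frac{\Ex|z-U_t|^2}{1+s-t}=w(t)\,\Ex|z-M_t|^2+\Ex|u_t-\bar u_t|^2-\Ex|u_t|^2 .
\]
Integrating over $[0,1]$ gives
\begin{equation}\label{eq:cost}
\frac12\int_0^1\Ex|u_t|^2\,dt+\frac{\Ex|z-U_1|^2}{2s}=\cC(z)+\frac12\int_0^1\Ex|u_t-\bar u_t|^2\,dt .
\end{equation}

Given any shift $z$, the linear equation $\frac{d}{dt}U_t=(M_t-U_t)/(1+s-t)$ with $U_0=0$ defines a drift with $u=\bar u$. We apply \eqref{eq:cost}, then \eqref{eq:Psi} with $v=z-U_1$, and then Lemma~\ref{lem:BD} with $h=\Psi(b'+\cdot)$, to get
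\[
\cJ_{b'}(z)\geq\Ex\Big[\tfrac12\int_0^1|u_t|^2\,dt-\Psi(b'+W_1+U_1)\Big]\geq-\ln\Ex\big[\emm^{\Psi(b'+W_1)}\big].
\]

Conversely, let $u$ be the optimal drift of Lemma~\ref{lem:BD} for this $h$. Each $h_t$ is increasing and $B$-Lipschitz in each coordinate, so $u_t\in[0,B]^E$. Also, $y=b'+W_1+U_1$ has distribution $\rho_{b'}$. Put $z^*=U_1+v(y)$. By \eqref{eq:cost},
\[
\cJ_{b'}(z^*)\leq\Ex\Big[\tfrac12\int_0^1|u_t|^2\,dt+\frac{|v(y)|^2}{2s}-\Phi(y+v(y))\Big]=\Ex\Big[\tfrac12\int_0^1|u_t|^2\,dt-\Psi(y)\Big].
\]
The right-hand side equals the lower bound above, so $z^*$ is a minimiser.
\end{proof}

Next we compare $\rho_{b'}$ with the RC model. Let $b^\pm=b\pm(1+s)\alpha$.

\begin{lemma}\label{lem:round}
If $y\sim\rho_{b^+}$, then $\{e:y_e>-2\alpha\}\preceq\pi_{p_2}$. If $y\sim\rho_{b^-}$, then $\{e:y_e>\alpha\}\succeq\pi_{p_1}$.
\end{lemma}

\begin{proof}
Fix an edge $e$ and condition on all the other coordinates of $y$. Let $\psi(y_e)$ be $\Psi(y)$ as a function of $y_e$, and let
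\[
D^+=\{e'\neq e:y_{e'}>-2\alpha\},\qquad D^-=\{e'\neq e:y_{e'}>\alpha\}.
\]
Consider the level sets $\{e':y_{e'}+v_{e'}>\ell\}$ with $v\in[0,\alpha]^E$ and $\ell\in(0,\alpha)$, which are the only ones that matter in \eqref{eq:Psi}. If $y_e\leq-\alpha$, then none of them contains $e$. If $y_e\geq\alpha$, then all of them do. So the increasing function $\psi$ equals a constant $\psi_0$ on $(-\infty,-\alpha]$ and a constant $\psi_1$ on $[\alpha,\infty)$. Apart from $e$, each of these level sets contains $D^-$ and is contained in $D^+$. Hence, for each $v\in[0,\alpha]^E$, moving $y_e$ from $-\alpha$ to $\alpha$ increases $\Phi(y+v)$ by an amount between $\partial_ef(D^-)$ and $\partial_ef(D^+)$. Writing $r=\emm^{\psi_1-\psi_0}$, we conclude that
\begin{equation}\label{eq:r}
1\leq\emm^{\partial_ef(D^-)}\leq r\leq\emm^{\partial_ef(D^+)}\leq q .
\end{equation}

Suppose that $y\sim\rho_{b^+}$. Conditionally, $y_e$ is a unit Gaussian with mean $b^+$, reweighted by $\emm^{\psi-\psi_0}$. This weight is $1$ on $(-\infty,-2\alpha]$ and at most $r$ elsewhere. By \eqref{eq:gap}, we have $\cN(b^++2\alpha)\leq a+2\alpha\leq\hat p_2$. So the conditional probability that $y_e>-2\alpha$ is at most
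\[
\varphi\big(r,\cN(b^++2\alpha)\big)\leq\varphi\big(\emm^{\partial_ef(D^+)},\hat p_2\big).
\]
This bound depends on the conditioning only through $D^+$, so it also holds when we condition only on $D^+$. Lemma~\ref{lem:holley} now gives the first claim.

Suppose that $y\sim\rho_{b^-}$. The weight is $r$ on $(\alpha,\infty)$, it is $1$ on $(-\infty,-\alpha]$, and it is at most $r$ in between. We have $\cN(b^-+\alpha)\leq a$ and $\cN(b^--\alpha)\geq a-2\alpha$. So the conditional probability that $y_e>\alpha$ is at least
\[
\frac{r\,\cN(b^--\alpha)}{1+(r-1)\cN(b^-+\alpha)}\geq\varphi(r,a)-\frac{2\alpha r}{1+(r-1)a}.
\]
On the other hand, \eqref{eq:gap} and \eqref{eq:r} give
\[
\varphi(r,a)-\varphi(r,\hat p_1)=\frac{r(a-\hat p_1)}{(1+(r-1)a)(1+(r-1)\hat p_1)}\geq\frac{2\alpha r}{1+(r-1)a}.
\]
Thus the conditional probability is at least $\varphi(r,\hat p_1)\geq\varphi(\emm^{\partial_ef(D^-)},\hat p_1)$, and Lemma~\ref{lem:holley} gives the second claim.
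\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimisers}]
Let $z^{*,\pm}$ and $y^\pm$ be given by Lemma~\ref{lem:optimal} for $b'=b^\pm$, and set $z^\pm=z^{*,\pm}\pm(1+s)\alpha$. These shifts take values in $[-2\alpha,B+3\alpha]^E\subseteq[-2B,2B]^E$. Adding a constant to a shift does not change the integral term of $\cC$. Expanding the first term of $\cC$ therefore shows that
\[
(\cJ\mp\alpha\Sigma)\big(z\pm(1+s)\alpha\big)-\cJ_{b^\pm}(z)
\]
does not depend on $z$, which proves (i).

For (ii), note that $b+W_1+z^\pm=y^\pm+v(y^\pm)$ with $0\leq v(y^\pm)\leq\alpha$. Hence $A^+\subseteq\{e:y^+_e>-2\alpha\}$ and $A^-\supseteq\{e:y^-_e>\alpha\}$, and Lemma~\ref{lem:round} applies.
\end{proof}

\section{Proof for the algorithm}\label{sec:algorithm}

In this section we prove Theorem~\ref{thm:between}.

\subsection{The energy of two paths}
To \emph{fork} a path $W$, draw a uniform time $t\in[0,1]$ and an independent Brownian motion $\tilde W$. Let $W'_r=W_r$ for $r\leq t$, and $W'_r=W_t+\tilde W_r-\tilde W_t$ for $r>t$. If $W$ is a Brownian motion, then so is $W'$. Moreover, given $t$ and $\cF_t$, the two paths are independent and identically distributed. For vectors $\zeta,\zeta'\in\R^E$, define the random function
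\[
H(\zeta,\zeta')=\frac{|\zeta|^2+|\zeta'|^2}{2(1+s)}+\frac{w(t)}2|\zeta-\zeta'|^2-\Phi(b+W_1+\zeta)-\Phi(b+W'_1+\zeta').
\]
It is submodular in $(\zeta,\zeta')$, because it is a sum of single-variable terms, the terms $-w(t)\zeta_e\zeta'_e$, and two translates of $-\Phi$. Since $w(t)\leq s^{-2}$, on the box where all coordinates lie in $[-2B,2B]$ it is $L$-Lipschitz in each coordinate, where
\[
L=7B/s^2 .
\]

\begin{lemma}\label{lem:pair}
For all shifts $z$ and $z'$, we have $\Ex\,H(z(W),z'(W'))\geq\cJ(z)+\cJ(z')$, with equality if $z=z'$.
\end{lemma}

\begin{proof}
Given $t$ and $\cF_t$, the vectors $z(W)$ and $z'(W')$ are independent. So the conditional expectation of $|z(W)-z'(W')|^2$ is the sum of their conditional variances and the squared distance between their conditional means. The last term is nonnegative, and it vanishes if $z=z'$. Multiplying by $w(t)/2$ and averaging gives the integral terms of $\cC(z)$ and $\cC(z')$. The other terms agree by definition.
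\end{proof}

\subsection{The recursion}
Set
\[
K=\Big\lceil\frac{4L^2}{\alpha^2}\ln\frac{16Bm}{\alpha\eps}\Big\rceil,\qquad N=\Big\lceil\frac{64BLm\,\emm^{K}}{\alpha^2\eps}\Big\rceil,\qquad\kappa=\frac{4B}{N}.
\]
For each edge we divide $[-2B,2B]$ into $N$ intervals of length $\kappa$, indexed by the \emph{cells} $\cU=E\times[N]$. A set $S\subseteq\cU$ is a \emph{stack} if $(e,j)\in S$ implies $(e,j')\in S$ for all $j'<j$. A stack represents the vector $\zeta(S)$ given by
\[
\zeta(S)_e=-2B+\kappa\,|\{j:(e,j)\in S\}| .
\]
Unions and intersections of stacks correspond to coordinatewise maxima and minima. So $H(\zeta(S),\zeta(S'))$ is a submodular function on pairs of stacks, which we view as subsets of two disjoint copies of $\cU$.

The algorithm keeps a score $Y(x)$ for each cell $x$, where a high score means that the shift should be above that cell. The array $Y$ is \emph{sorted} if $Y(e,1)\geq\cdots\geq Y(e,N)$ for every $e$. In that case, $\{Y>\ell\}$ is a stack for every real $\ell$. The algorithm is given in Figure~\ref{fig:alg}.

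\begin{figure}[h]
\begin{mdframed}
\textbf{Main routine.} Draw a Brownian path $W$ and let $Y=\textsc{Score}(K,W)$. Output $W_1$ and $\hat z=\zeta(\{Y>0\})$.

\medskip
\noindent$\textsc{Score}(k,W)$
\begin{enumerate}[(1),leftmargin=0.8cm]
\item If $k=0$, return the all-zero array.
\item Fork $W$ to obtain $t$, $W'$ and the function $H$.
\item Compute $Y=\textsc{Score}(k-1,W)$ and $Y'=\textsc{Score}(k-1,W')$, each with fresh randomness.
\item Give one copy of $\cU$ the scores $Y$ and a second copy the scores $Y'$. List the cells of both copies by decreasing score. Break ties by increasing $j$, then by a fixed order on $E$, and then by a uniformly random order of the two copies.
\item Starting from the pair of empty stacks, add the cells in this order. For a cell $x$ of the first copy, let $g(x)$ be $1/\kappa$ times the change in $H$ when $x$ is added.
\item For each edge, rearrange the $N$ values of $Y-g$ in decreasing order. Return the result.
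\end{enumerate}
\end{mdframed}
\caption{\label{fig:alg} The algorithm of Theorem~\ref{thm:between}.}
\end{figure}

The arrays $Y$ and $Y'$ are sorted, so by the tie-breaking rule every prefix of the list in step (4) is a pair of stacks. Thus step (5) is well defined and $|g(x)|\leq L$. It follows that all scores lie in $[-KL,KL]$.

There are fewer than $2^{K+1}$ calls to \textsc{Score}. The fork times do not depend on the paths, so they can all be drawn first, and each path is needed only at these times and at time $1$. Each call takes time polynomial in $mN$ and $2^K$. Since $K=O(\log(2m/\eps))$, both $2^K$ and $N$ are polynomial in $m/\eps$, and so is the total running time.

\subsection{Drift of the scores}
Let $S^+=S^+(W)$ be the largest stack with $\zeta(S^+)\leq z^+(W)$, and let $S^-=S^-(W)$ be the smallest stack with $\zeta(S^-)\geq z^-(W)$. The shifts $\bar z^\pm=\zeta(S^\pm)$ differ from $z^\pm$ by at most $\kappa$ in each coordinate. By the equality case of Lemma~\ref{lem:pair}, this rounding changes $\cJ$ by at most $Lm\kappa$. It changes $\alpha\Sigma$ by less. So Theorem~\ref{thm:minimisers}(i) implies that every shift $z$ satisfies
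\begin{equation}\label{eq:nearopt}
\cJ(z)-\cJ(\bar z^+)\geq\alpha\Sigma(z-\bar z^+)-2Lm\kappa,\qquad \cJ(z)-\cJ(\bar z^-)\geq\alpha\Sigma(\bar z^--z)-2Lm\kappa .
\end{equation}

The next lemma is the key step. It says that, on average over any level set of the scores, cells above $z^+$ lose score at rate $\alpha$ and cells below $z^-$ gain score at rate $\alpha$. The error term does not grow with $N$.

\begin{lemma}\label{lem:drift}
Let $W$ be a Brownian motion and $1\leq k\leq K$, and let $Y$ and $g$ be as in the call $\textsc{Score}(k,W)$. For every real $\ell$,
\[
\Ex\sum_{x\notin S^+,\ Y(x)>\ell}\big(g(x)-\alpha\big)\geq-2Lm,\qquad \Ex\sum_{x\in S^-,\ Y(x)\leq\ell}\big(-g(x)-\alpha\big)\geq-2Lm .
\]
\end{lemma}

\begin{proof}
Let $\xi$ and $\xi'$ be the internal randomness of the two recursive calls, that is, their fork times, auxiliary Brownian motions and tie-breaking orders. They are independent and identically distributed, and are independent of $(t,W,W')$. There is a measurable function $\mathsf Y$ such that $Y=\mathsf Y(W,\xi)$ and $Y'=\mathsf Y(W',\xi')$. For each value of $\xi$, define the shift
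\[
z_\xi(W)=\zeta\big(S^+(W)\cup\{\mathsf Y(W,\xi)>\ell\}\big).
\]

Define $g'$ on the second copy of $\cU$ in the same way as $g$ on the first. The cells of both copies with score greater than $\ell$ form a prefix of the list. We apply the first inequality of Lemma~\ref{lem:greedy} to this prefix and to the pair of stacks $(S^+(W),S^+(W'))$, and obtain
\[
\kappa\sum_{\substack{x\notin S^+(W)\\ Y(x)>\ell}}g(x)+\kappa\sum_{\substack{x\notin S^+(W')\\ Y'(x)>\ell}}g'(x)\ \geq\ H\big(z_\xi(W),z_{\xi'}(W')\big)-H\big(\bar z^+(W),\bar z^+(W')\big).
\]
Exchanging $(W,\xi)$ with $(W',\xi')$ and reversing the random order of the two copies preserves the joint distribution and exchanges the two sums. So the two sums have the same expectation. Applying Lemma~\ref{lem:pair} conditionally on $\xi$ and $\xi'$, the expectation of the right-hand side is at least $2\,\Ex_\xi\cJ(z_\xi)-2\cJ(\bar z^+)$. With \eqref{eq:nearopt}, this gives
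\[
\kappa\,\Ex\sum_{x\notin S^+,\ Y(x)>\ell}g(x)\geq\alpha\,\Ex_\xi\Sigma(z_\xi-\bar z^+)-2Lm\kappa=\alpha\kappa\,\Ex\big|\{Y>\ell\}\setminus S^+\big|-2Lm\kappa .
\]
Dividing by $\kappa$ proves the first claim.

For the second claim, take $z_\xi(W)=\zeta(S^-(W)\cap\{\mathsf Y(W,\xi)>\ell\})$. The same argument, with the second inequalities of Lemma~\ref{lem:greedy} and of \eqref{eq:nearopt}, gives
\[
-\kappa\,\Ex\sum_{x\in S^-,\ Y(x)\leq\ell}g(x)\geq\Ex_\xi\cJ(z_\xi)-\cJ(\bar z^-)\geq\alpha\kappa\,\Ex\big|S^-\setminus\{Y>\ell\}\big|-2Lm\kappa .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:between}]
Let $\lambda=\alpha/(2L^2)$, so that $\lambda L\leq1$. Let $Y_k$ be the output of $\textsc{Score}(k,W)$ for a Brownian motion $W$, and define
\[
Q_k^+=\Ex\sum_{x\notin S^+}\emm^{\lambda Y_k(x)},\qquad Q_k^-=\Ex\sum_{x\in S^-}\emm^{-\lambda Y_k(x)} .
\]
Fix $1\leq k\leq K$, and let $Y,g$ be as in the call $\textsc{Score}(k,W)$. The pair $(W,Y)$ has the same distribution as $(W,Y_{k-1})$. Since $Y(x)\leq KL$, we have $\emm^{\lambda Y(x)}=\int_{-\infty}^{KL}\lambda\emm^{\lambda\ell}\,\mathbf 1\{Y(x)>\ell\}\,d\ell$. So integrating the first bound of Lemma~\ref{lem:drift} over $\ell$ yields
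\begin{equation}\label{eq:weighted}
\Ex\sum_{x\notin S^+}\emm^{\lambda Y(x)}g(x)\geq\alpha Q^+_{k-1}-2Lm\,\emm^{K}.
\end{equation}

For each edge, the cells outside $S^+$ are those with the largest indices $j$, and step (6) gives them the smallest values. Sorting therefore cannot increase the sum that defines $Q_k^+$. Using $\emm^{-\lambda g(x)}\leq1-\lambda g(x)+\lambda^2L^2$ and \eqref{eq:weighted}, we get
\[
Q_k^+\leq\Ex\sum_{x\notin S^+}\emm^{\lambda(Y(x)-g(x))}\leq\Big(1-\frac{\lambda\alpha}2\Big)Q^+_{k-1}+2\lambda Lm\,\emm^K .
\]
The same recurrence holds for $Q_k^-$. Here we use the second bound of Lemma~\ref{lem:drift}, the identity $\emm^{-\lambda Y(x)}=\int_{-KL}^\infty\lambda\emm^{-\lambda\ell}\,\mathbf 1\{Y(x)\leq\ell\}\,d\ell$, and the fact that sorting gives the cells of $S^-$ the largest values.

Since $Q_0^\pm\leq mN$, the choice of $K$ and $N$ gives
\[
\frac{\kappa Q_K^\pm}{\alpha}\leq\frac{4Bm}{\alpha}\,\emm^{-K\alpha^2/(4L^2)}+\frac{4Lm\kappa\,\emm^K}{\alpha^2}\leq\frac\eps4+\frac\eps4 .
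\]
If $\hat z_e>z^+_e+\alpha$ for some edge $e$, then more than $\alpha/\kappa$ cells outside $S^+$ have positive score. By Markov's inequality, this has probability at most $\kappa Q_K^+/\alpha\leq\eps/2$. If $\hat z_e<z_e^--\alpha$ for some $e$, then more than $\alpha/\kappa$ cells of $S^-$ have score at most $0$, and this has probability at most $\kappa Q^-_K/\alpha\leq\eps/2$.
\end{proof}

\section{Proof for mixing of the RC dynamics}\label{sec:mixing}

In this section we index the model by $\theta=\ln\frac p{1-p}$, and write $\pi^\theta$, $P_{(\theta)}$ and $\Gamma^\theta$ for $\pi_p$, $P_p$ and $\Gamma_p$. Thus $\pi^\theta(F)\propto q^{c(F)}\emm^{\theta|F|}$. We use the following observation several times. If two random edge sets satisfy $X\subseteq X'$ on an event $\cG$ of probability at least $1-\eps_0$, then
\begin{equation}\label{eq:ordered}
\Pr[\cG,\ X\neq X']\leq\Ex\big[(|X'|-|X|)\mathbf 1_{\cG}\big]\leq\Ex|X'|-\Ex|X|+m\eps_0 .
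\end{equation}
We first bound the error of one annealing step by the autocovariance.

\begin{lemma}\label{lem:step}
If $|\theta'-\theta|=\eta$, then $\TV{\pi^{\theta'}P_{(\theta)}^T-\pi^\theta}\leq\eta\,\Gamma^\theta(T)+\eta^2m^3$.
\end{lemma}

\begin{proof}
Let $h(F)$ be the expected number of open edges after $T$ steps of $P_{(\theta)}$ from $F$, and let $\phi(\vartheta)=\Ex_{\pi^\vartheta}[h]$. The distributions $\pi^{\theta'}$ and $\pi^\theta$ are stochastically ordered, so by the monotone coupling $\pi^{\theta'}P_{(\theta)}^T$ and $\pi^\theta$ are too. By \eqref{eq:ordered} with $\eps_0=0$, their distance is at most $|\phi(\theta')-\phi(\theta)|$. Differentiating gives $\phi'(\theta)=\Cov_{\pi^\theta}(|F|,h(F))=\Gamma^\theta(T)$, which is nonnegative because $h$, and hence $\phi$, is increasing. Also,
\[
|\phi''(\vartheta)|=\big|\Ex_{\pi^\vartheta}\big[(|F|-\Ex|F|)^2(h-\Ex h)\big]\big|\leq m^3 .
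\]
The claim follows from Taylor's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Let $\theta_1\leq\theta\leq\theta_2$ correspond to $p_1\leq p\leq p_2$. Put $\Lambda=\theta_2-\theta_1$, $C=6\max\{\Lambda,\Lambda^2\}$, $J=\lceil Cm^4/\eps\rceil$ and $\eps_0=\eps/(6m)$. Take $(F_1,\hat F,F_2)$ from Theorem~\ref{thm:main}, and let $\cG$ be the event that $F_1\subseteq\hat F\subseteq F_2$.

We run three chains under the monotone coupling for $J$ stages of $T$ steps each. The middle chain starts from $\hat F$ and always uses the parameter $\theta$. The lower chain starts from $F_1$ and uses $\theta_1+\frac jJ(\theta-\theta_1)$ in stage $j$. The upper chain starts from $F_2$ and uses $\theta_2-\frac jJ(\theta_2-\theta)$ in stage $j$. Let $X$, $X^-$ and $X^+$ be their final states. On the event $\cG$ we have $X^-\subseteq X\subseteq X^+$.

Let $\eps^\pm$ be the total variation distance of $X^\pm$ from $\pi^\theta$. The two outer chains start exactly at equilibrium, and a Markov step does not increase total variation distance. So the errors from Lemma~\ref{lem:step} add up over the stages, and \eqref{eq:hyp} gives
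\[
\eps^-+\eps^+\leq\frac{\Lambda\eps}{Cm}+\frac{\Lambda^2m^3}{J}\leq2\eps_0 .
\]
Hence $\Ex|X^+|-\Ex|X^-|\leq2m\eps_0$, and by \eqref{eq:ordered} we have $\Pr[\cG,\ X^-\neq X^+]\leq3m\eps_0$. It follows that $\Pr[X\neq X^+]\leq(3m+1)\eps_0$. The distance of $X$ from $\pi^\theta$ is therefore at most $(3m+3)\eps_0\leq\eps$.
\end{proof}

We finish with the two supplements mentioned in the introduction; their proofs are in Appendix~\ref{app:mixing}. The first lists conditions that imply \eqref{eq:hyp}.

\begin{lemma}\label{lem:sufficient}
Let $q\geq1$ and $p\in(0,1)$.
\begin{enumerate}[(i)]
\item With $d(F)=\TV{P_p^T(F,\cdot)-\pi_p}$, we have $\Gamma_p(T)\leq m^2\min\big\{d(E),\,d(\emptyset),\,\Ex_{\pi_p}[d]\big\}$.
\item Let $A\geq1$ and $\eta\geq0$, and suppose that every $h:2^E\to\R$ satisfies
\[
\Var_{\pi_p}(h)\leq A\,\langle h,h-P_ph\rangle_{\pi_p}+\eta(\max h-\min h)^2 .
\]
Then $\Gamma_p(2k)\leq m^2(\emm^{-k/A}+\eta)$ for all integers $k\geq0$.
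\end{enumerate}
\end{lemma}

The second bounds the distance from equilibrium by a quantity that can be estimated by simulation. Under \eqref{eq:hyp}, Theorem~\ref{thm:mixing} shows that both of its chains converge, so this quantity becomes small.

\begin{lemma}\label{lem:certificate}
Let $p_1<p<p_2$. Let $(X_t^-)$ and $(X^+_t)$ be the RC dynamics at $p$, initialised from the outputs of Theorem~\ref{thm:main} for $[p_1,p]$ and $[p,p_2]$ respectively, each run with error $\eps_0$. Then, on every graph and for every $t$,
\[
\TV{X_t^+-\pi_p}\leq\Ex|X_t^+|-\Ex|X_t^-|+3m\eps_0 .
\]
\end{lemma}

\appendix

\section{Remaining Proofs for Section~\ref{sec:intro}}\label{app:intro}

\begin{proof}[Proof of Corollary~\ref{cor:most}]
Divide $[0,1]$ into $k=\lceil4/\gamma^2\rceil$ intervals of equal length. The function $\phi(p)=\Ex_{\pi_p}[h]$ is increasing with values in $[0,1]$, so it grows by more than $\gamma/2$ on at most $2/\gamma$ of them. Discard these intervals, as well as the first and the last. The discarded set has measure at most $(2+2/\gamma)/k\leq\gamma$.

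Given $p$ in an interval $[p_1,p_2]$ other than the first and the last, the algorithm runs Theorem~\ref{thm:main} on this interval with $\eps=\gamma/4$. Then $\phi(p_1)-\gamma/4\leq\Ex\,h(\hat F)\leq\phi(p_2)+\gamma/4$. If the interval was not discarded, this gives $|\Ex\,h(\hat F)-\phi(p)|\leq3\gamma/4$. By Chebyshev's inequality, the average of $h(\hat F)$ over $\lceil16/\gamma^2\rceil$ independent runs is within $\gamma/4$ of its mean with probability at least $3/4$.
\end{proof}

\section{Remaining Proofs for Section~\ref{sec:prelims}}\label{app:prelims}

\begin{proof}[Proof of Lemma~\ref{lem:greedy}]
If $x_i\notin S$, then submodularity for $I_i$ and $S\cup I_{i-1}$ gives $\Delta(x_i)\geq H(S\cup I_i)-H(S\cup I_{i-1})$. If $x_i\in S$, the right-hand side is zero. Summing over $i\leq|I|$ gives the first inequality.

If $x_i\in S$, then submodularity for $I_{i-1}$ and $S\cap I_i$ gives $\Delta(x_i)\leq H(S\cap I_i)-H(S\cap I_{i-1})$. If $x_i\notin S$, the right-hand side is zero. Summing over $i>|I|$ gives the second inequality.
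\end{proof}

\section{Remaining Proofs for Section~\ref{sec:mixing}}\label{app:mixing}

\begin{proof}[Proof of Lemma~\ref{lem:sufficient}]
Let $h_t(F)$ be the expected number of open edges after $t$ steps from $F$, and let $\mu=\Ex_{\pi_p}|F|$. The function $h_t$ is increasing with values in $[0,m]$ and mean $\mu$.

For (i), we have $|h_T(F)-\mu|\leq m\,d(F)$ and
\[
\Gamma_p(T)=\Ex_{\pi_p}\big[|F|\,(h_T(F)-\mu)\big]=\Ex_{\pi_p}\big[(m-|F|)(\mu-h_T(F))\big].
\]
The first expression is at most $m(h_T(E)-\mu)\leq m^2d(E)$, and it is also at most $m^2\,\Ex_{\pi_p}[d]$. The second is at most $m(\mu-h_T(\emptyset))\leq m^2d(\emptyset)$.

For (ii), the operator $P_p$ is an average of orthogonal projections in $L^2(\pi_p)$, so it is self-adjoint with spectrum in $[0,1]$. Hence $v_k:=\Var_{\pi_p}(h_k)$ equals $\Gamma_p(2k)$, and
\[
v_k-v_{k+1}=\langle h_k,h_k-P_p^2h_k\rangle_{\pi_p}\geq\langle h_k,h_k-P_ph_k\rangle_{\pi_p}\geq(v_k-\eta m^2)/A .
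\]
So $v_{k+1}-\eta m^2\leq(1-1/A)(v_k-\eta m^2)$, and the claim follows since $v_0\leq m^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:certificate}]
Let $\mu=\Ex_{\pi_p}|F|$. By Theorem~\ref{thm:main} and the monotone coupling, $X_t^+$ contains the state of a stationary chain with probability at least $1-\eps_0$. By \eqref{eq:ordered}, its distance from $\pi_p$ is at most $\Ex|X_t^+|-\mu+(m+1)\eps_0$. Likewise, $X_t^-$ is contained in the state of a stationary chain with probability at least $1-\eps_0$, so $\Ex|X_t^-|\leq\mu+m\eps_0$. Combining the two bounds gives the claim.
\end{proof}

\end{document}
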